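# The periodic Benjamin equation is globally well-posed in $H^{-1}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Benjamin equation on the circle is globally well-posed in $H^s$ for $s\ge-1$ and ill-posed for $s<-1$. Thus the sharp Kappeler–Topalov threshold for KdV survives a second-order nonlocal perturbation with no known Lax pair. On the line, we prove global a priori bounds in $H^s$ for $-1\le s<0$.

## 1. Introduction

Rescaling time and amplitude puts the Benjamin equation [B] in the form
$$q_t+q'''-\nu\mathcal Hq''=6qq'. \tag{1.1}$$
Here $q$ is real, $\nu\in\mathbb R$, $\mathcal H$ is the Hilbert transform, and $x\in\mathbb R$ or $x\in\mathbb T=\mathbb R/2\pi\mathbb Z$. Data in $H^\infty$ give global smooth solutions.

**Previous results.** Linares [L] proved global well-posedness in $L^2$ on both domains. On $\mathbb R$, local well-posedness for $s>-3/4$ is due to Kozono, Ogawa and Tanisaka [KOT]. Li and Wu [LW] made it global, and Chen, Guo and Xiao [CGX] reached $s=-3/4$. On $\mathbb T$, the lowest regularity I know of is the small-data local result of Shi and Li [SL] for $s\ge-1/2$. See [KLPS] for a survey.

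For KdV ($\nu=0$), the exponents $-3/4$ and $-1/2$ are the limits of contraction arguments [CCT]. The true threshold is $-1$, by Kappeler–Topalov [KT], Killip–Vişan [KV] and Molinet [Mo]. The well-posedness proofs at that regularity use the exact integrability of the flow. The recent method of Chapouto, Correia and Ramos [CCR] avoids integrability, but in the $H^s(\mathbb R)$ scale it requires $s>-3/4$.

**Theorem A.** *Let $\nu\in\mathbb R$.*

1. *For $-1\le s<0$ and every $T>0$, the solution map of (1.1) on smooth data extends uniquely to a continuous map $H^s(\mathbb T)\to C([-T,T];H^s(\mathbb T))$.*
2. *There are smooth periodic solutions $q_k$ with $q_k(0)\to0$ in $H^s$ for all $s<-1$, such that for no $T>0$ does $q_k(t)\to0$ in distributions for a.e. $t\in(0,T)$.*

Put $\|q\|_{H^{-1}_\kappa}=\|(2\kappa+\partial)^{-1}q\|_{L^2}$.

**Theorem B.** *There is $c=c(\nu)>0$ such that every smooth solution on $\mathbb R$ or $\mathbb T$ satisfies*
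$$(1+T)\big(\|q(0)\|_{H^{-1}_\kappa}^2+\kappa^{-2}\big)\le c\quad\Longrightarrow\quad\sup_{|t|\le T}\|q(t)\|_{H^{-1}_\kappa}\le2\|q(0)\|_{H^{-1}_\kappa}.$$

The hypothesis holds for all large $\kappa$, uniformly on compact subsets of $H^{-1}$. Integrating the squared conclusion against $\kappa^{2s+1}d\kappa$ gives, for $-1<s<0$,
$$\|q(t)\|_{H^s}\lesssim_s\big((1+|t|)(1+\|q(0)\|_{H^s}^2)\big)^{\frac{|s|}{2+2s}}\|q(0)\|_{H^s}.$$
This extends the global bounds of [LW, CGX] to the range known for KdV [BK, KV]. I do not prove uniqueness on the line below $-3/4$.

**Method.** A Miura map adapted to (1.1) gives an equation of mKdV type in $L^2$ (§2). Modified energies in that variable give Theorem B (§3).

The obstacle to uniqueness is that the $n$th KdV frequency has Lipschitz constant of order $n$ on $H^{-1}$. We correct the $n$th Birkhoff coordinate of KdV so that (1.1) rotates it, up to an error $O(1/n)$ (§6). This exactly compensates the loss. The estimates on Birkhoff coordinates that we need come from Magri's second Poisson bracket [Ma] (§§4–5).

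We also borrow ideas from the I-method [CKSTT, LW], modified Miura maps [CCT, CCR], differentiation by parts [BIT], short-time estimates [KTz], Young integration [G], Kodama's normal form [Ko], and the treatment of resonant phases in [TT].

## 2. An adapted Miura map

### Conventions

Let $D=-i\partial$, $\omega(\xi)=\xi^3+\nu\xi|\xi|$ and $\mathcal D=\partial_t-i\omega(D)$. Then (1.1) reads $\mathcal Dq=3(q^2)'$. It is invariant under $(t,x)\mapsto(-t,-x)$, so we consider positive times.

Write $\|f\|_p$ for the $L^p$ norm and $\|f\|_*=\sup|\hat f|$. On $\mathbb T$, frequency integrals are sums, $\langle f\rangle$ is the mean, and $\partial^{-1}f$ is the mean-zero primitive of $f-\langle f\rangle$. A multilinear multiplier and its symbol share a letter. Fix $N_0=100(1+|\nu|)$. Fix an even, piecewise polynomial $\chi\in C^{10}$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

A symbol is *tame* if it is semialgebraic, with complexity bounded independently of all parameters. On any line its real and imaginary parts have boundedly many intervals of monotonicity. Its variation on the line is therefore controlled by its supremum. Functions of bounded variation are $L^p$ multipliers for $1<p<\infty$, so a tame bilinear symbol satisfies
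$$\|m(f,g)\|_*\lesssim\sup|m|\cdot\min\big(\|f\|_2\|g\|_2,\ \|f\|_4\|g\|_{4/3}\big). \tag{2.1}$$

With $\mathsf m=\max(|\xi_1|,|\xi_2|,|\xi_1+\xi_2|)$ we have
$$\omega(\xi_1+\xi_2)-\omega(\xi_1)-\omega(\xi_2)=\xi_1\xi_2(\xi_1+\xi_2)(3+2\nu/\mathsf m). \tag{2.2}$$
If $\xi_1+\dots+\xi_4=0$, put $j_k=\xi_k+\xi_4$ for $k\le3$. Then $\max|j_k|\sim\max|\xi_k|$, and
$$\Big|\sum\omega(\xi_k)\Big|\sim|j_1j_2j_3|\qquad\text{if }\max|\xi_k|\ge N_0. \tag{2.3}$$
Indeed, the cubic part has modulus $3|j_1j_2j_3|$. The rest is a second difference of $\nu\xi|\xi|$, so it is at most $2|\nu|$ times the product of the two smallest $|j_k|$.

### The transformation

For $K\ge\kappa\gg N_0$ define bilinear multipliers
$$R=R_K=-\frac{2\nu(1-\chi(\mathsf m/K))}{3\mathsf m+2\nu},\qquad B=B_K=2\nu\chi(\mathsf m/K)\frac{\xi_1\xi_2}{\mathsf m}.$$
The function $\mathsf m$ is linear on each sector where $\xi_1,\xi_2,\xi_1+\xi_2$ have fixed signs. Riesz projections and the Coifman–Meyer theorem thus give, for $(p,\tilde p)=(4,2)$ or $(2,4/3)$,
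$$K\|R(f,g)\|_{\tilde p}+\|R(f,g)'\|_{\tilde p}+K^{-1}\|B(f,g)\|_{\tilde p}\lesssim\|f\|_4\|g\|_p. \tag{2.4}$$

Define $V=\kappa+v$ by
$$q=V'+a,\qquad a=V^2-\kappa^2+r,\qquad r=R(w,w). \tag{2.5}$$
We take $w=v$, except in §6, where we take $w=V$.

**Lemma 2.1.** *For large $\kappa$ and complex $q$ with $\|q\|_{H^{-1}_\kappa}<2$, (2.5) has a unique solution with $\|v\|_2\le3$. It is holomorphic in $q$, smooth if $q$ is, and satisfies $\|v\|_2=(1+O(\kappa^{-1/2}))\|q\|_{H^{-1}_\kappa}$.*

*The operator $\mathcal A=\partial+2V+2R(w,\cdot)$ is invertible, with*
$$|\widehat{\mathcal A^{-1}f}(\xi)|\lesssim\|f\|_*/(\kappa+|\xi|).$$
*If $q$ solves (1.1), then*
$$\mathcal DV=6aV'+E,\qquad \mathcal AE=B(V,V)'+\mathcal Q,\qquad \mathcal Q=6ar'-12R(w,aV'). \tag{2.6}$$

*Proof.* Let $\mathcal G=(2\kappa+\partial)^{-1}$, so that $\|\mathcal Gf\|_2\lesssim\kappa^{-1/2}\|f\|_*$. Then $v=\mathcal G(q-v^2-r)$ is solved by contraction, and smoothness follows by bootstrapping. Also $\mathcal A=\mathcal G^{-1}+\mathcal V$, where $\mathcal Vf=2vf+2R(w,f)$ and $\|\mathcal V\mathcal Gf\|_*\lesssim\kappa^{-1/2}\|f\|_*$. A Neumann series inverts $\mathcal A$.

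By (2.2),
$$\mathcal Da=2V\mathcal DV+2R(w,\mathcal DV)+3(V'^2)'-B(V,V)'.$$
Hence $\mathcal Dq=3(q^2)'$ becomes $\mathcal A\mathcal DV=6(aV')'+6aa'+B(V,V)'$. Subtract $\mathcal A(6aV')$. ∎

To estimate $\mathcal Q$ we always write $v^2v'=(v^3)'/3$ and $rv'=(rv)'-r'v$, and then use (2.1) and (2.4).

### An $L^4$ estimate

For even $\alpha\ge0$,
$$\int\alpha(j)\alpha(k)\,|u_1(\xi)u_2(\xi+j)u_3(\xi+k)u_4(\xi+j+k)|\le\begin{cases}\|\alpha\|_2^2\prod_i\|u_i\|_2,\\ \|\alpha\|_{4/3}^2\|u_1\|_\infty\prod_{i>1}\|u_i\|_2.\end{cases} \tag{2.7}$$
For the first bound, apply Cauchy–Schwarz to $\alpha(j)u_1u_4$ and $\alpha(k)u_2u_3$. For the second, use $\|\alpha*u\|_4\le\|\alpha\|_{4/3}\|u\|_2$. By symmetry, any one of the four factors may be placed in $L^\infty$.

**Lemma 2.2.** *Let $\mathcal Du=f'$ on a time interval $I$, with $\hat u$ supported in $|\xi|\ge N\ge N_0$. Put $e=\sup_I\|u\|_2$. For every $b\ge1$,*
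$$\int_I\|u\|_4^4\lesssim\Big(b|I|+\frac1{bN}\Big)e^4+b^{-1/2}e^3\int_I\|f\|_*.$$

*Proof.* We may assume that $u$ has positive frequencies. Write $\int|u|^4dx$ as an integral over the frequencies $\xi,\ \xi+j,\ \xi+k,\ \xi+j+k$. The region $\min(|j|,|k|)\le b$ contributes $O(be^4)$ at each time.

Elsewhere, integrate by parts in time using the phase $jk(3(2\xi+j+k)+2\nu)$. Its last factor dominates all four frequencies. Apply (2.7), with $\alpha(j)=1_{|j|>b}/|j|$, to the boundary terms and to the terms containing $f$. ∎

## 3. Proof of Theorem B

Take $K=\kappa$ and $w=v$. Assume $\|v\|_2\le\varepsilon\le1$ on $[0,T]$. In this section $S=\|v\|_4$, and constants depend only on $\nu$.

We have $\mathcal Q=\kappa\mathcal Q_3+\mathcal Q_4$, where $\mathcal Q_3=12(vr'-R(v,(v^2)'))$ and $\mathcal Q_4$ is quartic. Both have bounded symbols, and
$$\|B(v,v)'\|_*\lesssim\kappa^2\varepsilon^2,\qquad\|\mathcal Q_3\|_*\lesssim\varepsilon S^2,\qquad\|\mathcal Q_4\|_*\lesssim S^4.$$
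Expand $E=\sum_{k\ge2}E_k$ by degree in $v$. Each step of the Neumann series gains $C\kappa^{-1/2}\varepsilon$. Therefore
$$|\hat E(\xi)|\lesssim\frac{\kappa^2\varepsilon^2+S^4}{\kappa+|\xi|},\qquad\|E_{\ge4}\|_2\lesssim\frac{S^4+\kappa\varepsilon^4}{\kappa^{1/2}},\qquad\|E_{\ge5}\|_2\lesssim\frac{\varepsilon S^4}\kappa+\varepsilon^5. \tag{3.1}$$
For $k=2,3,4$, the symbol of $E_k$ is $O(\kappa^{4-k}/(\kappa+|\xi|))$, where $\xi$ is the output frequency. The equation is
$$\mathcal Dv=F'+F_1+E,\qquad F=6\kappa v^2+2v^3+6rv,\qquad F_1=-6r'v. \tag{3.2}$$

Apply Lemma 2.2 with $b=N=\kappa^{2/3}$, and use Bernstein's inequality at lower frequencies. Here $\|f\|_*\lesssim\kappa\varepsilon^2+S^4/\kappa$. Absorbing the last term gives
$$\int_0^TS^4\,dt\lesssim\kappa^{2/3}(1+T)\varepsilon^4. \tag{3.3}$$

Let $\Lambda_k(m;f_1,\dots,f_k)$ be the integral of $m\prod\hat f_i(\xi_i)$ over $\sum\xi_i=0$, normalized so that $m=1$ gives $\int\prod f_i$. Write $\Lambda_k(m)$ when all $f_i=v$. Put $\Omega_k=\sum\omega(\xi_i)$.

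### Quintic terms

**Lemma 3.1.** *If $|m|\lesssim(\kappa+\min|\xi_i|)^{-1}$, then $\big|\int_0^T\Lambda_5(m)\,dt\big|\lesssim(1+T)\varepsilon^5$.*

*Proof.* The region $\max|\xi_i|\lesssim\kappa^{2/3}$ contributes $O(\varepsilon^5)$ at each time. Restrict $m$ to $N\le\max|\xi_i|<2N$, with $N\ge\kappa^{2/3}$ dyadic, and set $\lambda=\kappa^{4/3}N$.

*Step 1: free waves.* We claim that for $|J|\le1/\lambda$,
$$\Big|\int_J\Lambda_5(m;e^{it\omega(D)}f_1,\dots,e^{it\omega(D)}f_5)\,dt\Big|\lesssim|J|^{1/4}\lambda^{-3/4}\prod\|f_i\|_2. \tag{3.4}$$
It suffices to show, for $b\ge\kappa^{2/3}$, that
$$\int_{|\Omega_5|\le Nb^2}|m|\prod|\hat f_i|\lesssim\kappa^{-1}b^{3/2}\prod\|f_i\|_2. \tag{3.5}$$
Indeed, take $Nb^2=2^k/|J|$ and sum over $k\ge0$ with weights $2^{-k}|J|$.

Localize to $\kappa+\min|\xi_i|\sim M$. We divide the frequencies into a triple and a pair, each with sum of size $N$. In each group we fix the sum, restrict $\sum\omega(\xi_i)$ to an interval of length $O(Nb^2)$, and measure the resulting set.

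For the pair, the second derivative of $\sum\omega(\xi_i)$ has size $N$. So the measure, or the number of lattice points, is $O(b)$. The triple is chosen as follows.

- If $\min|\xi_i|\ge N/100$, take three frequencies of the same sign. The Hessian of $\sum\omega(\xi_i)$ is definite and of size $N$ on a convex domain. Polar coordinates about the extremum give area $O(b^2)$.
- Otherwise let $\xi_1$ be the largest and $\xi_5$ the smallest in modulus. Since $\sum_{i=2}^4(\xi_1+\xi_i)=2\xi_1-\xi_5$, some $i\in\{2,3,4\}$ has $|\xi_1+\xi_i|\ge N/2$. Take $(\xi_1,\xi_i,\xi_5)$. For fixed $\xi_i$, the derivative in $\xi_5$ has size $N^2$. Again the area is $O(b^2)$.

On $\mathbb T$, slice by $\xi_5$ in the second case and by any member of the triple in the first. There are $O(M)$ slices, each consisting of $O(1)$ intervals. The slice length is a tame function of size $O(b)$. So there are $O(b^2+M)$ lattice points.

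Cauchy–Schwarz now bounds this part of (3.5) by $M^{-1}b^{1/2}(b^2+M)^{1/2}\prod\|f_i\|_2$. Summing over dyadic $M\gtrsim\kappa$ proves (3.5).

*Step 2: increments.* Put $\varrho=1+S^4/(\kappa^{2/3}\varepsilon^4)$ and $d\mu=\varrho\,dt$. By (3.1)–(3.3),
$$\mu([0,T])\lesssim1+T,\qquad\|F\|_{4/3}+\|F_1\|_{4/3}\lesssim\kappa^{7/6}\varepsilon\varrho^{3/4},\qquad\|E\|_2\lesssim\kappa^2\varepsilon\varrho.$$
Let $P_N$ be a smooth projection to $|\xi|\sim N$, equal to $1$ on $N/4\le|\xi|\le2N$. Set
$$g_N=\|P_Nv\|_2+\frac{\|P_NF\|_{4/3}+\|P_NF_1\|_{4/3}}{\kappa^{7/6}\varrho^{3/4}}+\frac{\|P_NE\|_2}{\kappa^2\varrho},\qquad e_J^2=\lambda\int_Jg_N^2\,d\mu.$$
By Littlewood–Paley theory and Minkowski's inequality, $\sum_Ng_N^2\lesssim\varepsilon^2$.

Let $\delta=\lambda\mu(J)\le1$. Lemma 2.2 with $b=(M|J|)^{-1/2}$ bounds a free wave of frequency $M\lesssim N$ in $L^4_{t,x}(J)$ by $(|J|/M)^{1/8}$ times its $L^2$ norm. Bounded frequencies are covered by Bernstein's inequality. By duality, (3.2) and Hölder's inequality, the $L^2$ increments over $J$ of
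$$e^{-it\omega(D)}P_{\lesssim N}v\quad\text{and}\quad e^{-it\omega(D)}P_Nv$$
are $O(\delta^{7/8}\varepsilon)$ and $O(\delta^{3/8}e_J)$, respectively.

*Step 3: summation.* We may replace the two factors of highest frequency by $P_Nv$ and the others by $P_{\lesssim N}v$. Let $\mu(I)=1/\lambda$. Step 2 gives $\sup_I\|P_Nv\|_2\lesssim e_I$.

Divide $I$ into $2^k$ intervals of equal $\mu$-measure. On each, replace every factor by the free wave that agrees with it at the left endpoint. The resulting integrals converge to $\int_I\Lambda_5(m)\,dt$ as $k\to\infty$.

At level $k$ the two kinds of increments sum to $O(2^{k/8}\varepsilon)$ and $O(2^{k/8}e_I)$. By (3.4), consecutive levels therefore differ by $O(\lambda^{-1}2^{-k/4}2^{k/8}\varepsilon^3e_I^2)$. Thus
$$\Big|\int_I\Lambda_5(m)\,dt\Big|\lesssim\varepsilon^3\int_Ig_N^2\,d\mu.$$
Partition $[0,T]$ into such intervals and one shorter interval. The latter contributes $O(\varepsilon^5/\lambda)$ by the same argument. Sum over the intervals and over $N$. ∎

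### The modified energy

**Cubic correction.** Let
$$\mathsf p(\xi)=1-\frac{\nu|\xi|}{4\kappa^2}\chi(\xi/\kappa),\qquad\mathcal E_2=\tfrac12\int v\,\mathsf p(D)v.$$
Then $\dot{\mathcal E}_2=\int\mathsf p(D)v\,\mathcal Dv$. Its cubic part has the symmetric symbol
$$m_3=-2i\kappa\sum\xi_k\mathsf p(\xi_k)-\frac{2i\nu\chi(\mathsf m/\kappa)\xi_1\xi_2\xi_3}{3\mathsf m}\sum\frac{\mathsf p(\xi_k)}{2\kappa-i\xi_k}.$$
For $\mathsf m\le\kappa$, the choice of $\mathsf p$ reduces this to
$$m_3=\frac{i\nu\xi_1\xi_2\xi_3}{6\kappa^2\mathsf m}\sum\frac{\xi_k^2+\nu|\xi_k|}{2\kappa-i\xi_k}.$$
Put $\sigma_3=-(1-\chi(\mathsf m/N_0))m_3/(i\Omega_3)$. This symbol is continuous. On each sign sector, for $k\le2$,
$$|\nabla^k\sigma_3|\lesssim\kappa^{-3}\mathsf m^{1-k}\quad(\mathsf m\le\kappa),\qquad|\nabla^k\sigma_3|\lesssim\kappa^{-k}\mathsf m^{-2}\quad(\mathsf m\ge\kappa).$$
For the second bound, let $\xi_3$ be the smallest frequency. Then $\sum\xi_i\mathsf p(\xi_i)/\xi_3$ equals $\mathsf p(\xi_3)-1$ minus a divided difference of $\xi(\mathsf p(\xi)-1)$. Note also that $\sigma_3=0$ if all $|\xi_i|\ge2\kappa$.

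Let $\mathcal E=\mathcal E_2+\Lambda_3(\sigma_3)$. The cubic part of $\dot{\mathcal E}$ is $\Lambda_3(\chi(\mathsf m/N_0)m_3)=O(\kappa^{-3}\varepsilon^3)$.

**The quartic symbol.** The quartic part of $\dot{\mathcal E}$ is
$$\Lambda_4(m_4)=\int\mathsf p(D)v\,\big(2(v^3)'+6rv'+E_3\big)+3\Lambda_3\big(\sigma_3;v,v,6\kappa(v^2)'+E_2\big),$$
where $m_4$ is taken symmetric. Use $\int v(v^3)'=0$ and $2\int rvv'=-\int r'v^2$. Write $j=\xi_1+\xi_2$, $R_{kl}=R(\xi_k,\xi_l)$ and $\mathsf e=ijB(\xi_1,\xi_2)/(2\kappa+ij)$. Then $m_4$ is a linear combination of permutations of
$$\xi_4(\mathsf p(\xi_4)-1),\qquad jR_{12},\qquad(\mathsf p(\xi_4)-1)\xi_3R_{12},\qquad\sigma_3(j,\xi_3,\xi_4)(6i\kappa j+\mathsf e),$$
$$\frac{\mathsf p(\xi_4)}{2\kappa-i\xi_4}\,\kappa j(R_{12}-R_{34}),\qquad\frac{\mathsf p(\xi_4)}{2\kappa-i\xi_4}(1+R_{34})\,\mathsf e.$$
Let $N=\max|\xi_k|$. Each listed symbol is continuous, and is $C^2$ off the hyperplanes $\xi_k=0$ and $j_k=0$. Differentiating them gives
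$$|m_4|\lesssim\min(1,N^2/\kappa^2),\qquad|\nabla m_4|\lesssim\frac N{\kappa(\kappa+N)}. \tag{3.6}$$
Where all $|\xi_k|\sim N$, it also gives $|\nabla^2m_4|\lesssim(\kappa+N)^{-2}$.

We claim that $m_4(\xi,-\xi,\eta,-\eta)=0$ if $N\ge2N_0$. To see this, expand $\mathcal E$ in powers of $q$ instead of $v$. Its symmetric symbols $e_k$ are continuous functions of real frequencies, the same for both domains. By (1.1), the symbols of $\dot{\mathcal E}$ are
$$d_k=i\Omega_ke_k+3i(k-1)\big[(\xi_{k-1}+\xi_k)\,e_{k-1}(\xi_1,\dots,\xi_{k-1}+\xi_k)\big]_{\rm sym}.$$
For $\mathsf m\ge2N_0$ we have $d_3=0$, so $e_3$ is even there. At $(\xi,-\xi,\eta,-\eta)$ we have $\Omega_4=0$, and the nonzero symmetrized terms cancel in pairs. Hence $d_4=0$ at that point.

Finally, $d_4$ differs from $m_4/\prod(2\kappa+i\xi_k)$ only by terms containing the leftover symbol $\chi(\mathsf m/N_0)m_3$. These vanish at our point, because each triple involved has either a zero frequency or $\mathsf m\ge2N_0$. This proves the claim.

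Now let $N\ge\kappa^{2/3}$ and $|j_1|\le|j_2|\le|j_3|$. Then
$$|m_4|\lesssim\frac{|j_1j_2|}{\kappa(\kappa+N)}.$$
If $|j_2|\ge N/100$, this follows by integrating the gradient bound from $j_1=0$. Otherwise, integrate $\partial_{j_1}\partial_{j_2}m_4$ over the rectangle with opposite corners $(0,0)$ and $(j_1,j_2)$.

Put $\sigma_4=-1_{N\ge\kappa^{2/3}}\,m_4/(i\Omega_4)$, with $\sigma_4=0$ where $\Omega_4=0$. By (2.3),
$$N|\sigma_4|\lesssim\min\Big(\frac1{\kappa(\kappa+N)},\ \frac1{(\kappa+|j_1|)(\kappa+|j_2|)}\Big). \tag{3.7}$$

**Conclusion.** By (2.7) and the bounds above,
$$\mathcal E+\Lambda_4(\sigma_4)=\tfrac12\|v\|_2^2+O(\varepsilon^2/\kappa).$$
Apart from the cubic term $O(\kappa^{-3}\varepsilon^3)$, its time derivative consists of the following.

1. The part of $\Lambda_4(m_4)$ with $N<\kappa^{2/3}$. This is $O(\varepsilon^4)$ by (3.6).
2. Multiples of $\int\mathsf p(D)v\,E_4$, of $\Lambda_3(\sigma_3;v,v,2(v^3)'+6rv'+E_3)$, and of $\Lambda_4(\sigma_4;v,v,v,\kappa(v^2)')$. Lemma 3.1 applies to each.
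3. Multiples of $\int\mathsf p(D)v\,E_{\ge5}$ and of $\Lambda_3(\sigma_3;v,v,E_{\ge4})$. These are $O(\varepsilon^4+S^4/\kappa)$ by (3.1).
4. The term $4\Lambda_4(\sigma_4;v,v,v,\mathcal Dv-6\kappa(v^2)')$. By (2.7), (3.1) and (3.7), it is $O\big(\kappa^{-1/2}\varepsilon^3(\varepsilon S^2+\kappa^{1/3}\varepsilon^2+S^4/\kappa)\big)$.

Using (3.3), we obtain
$$\big|\|v(T)\|_2^2-\|v(0)\|_2^2\big|\lesssim\kappa^{-1}\varepsilon^2+(1+T)(\varepsilon^4+\kappa^{-3}\varepsilon^3).$$
A continuity argument with $\varepsilon=3\|q(0)\|_{H^{-1}_\kappa}$ proves Theorem B. ∎

## 4. Birkhoff coordinates and the second bracket

From now on we work on $\mathbb T$. Fix a real mean-zero $q_*\in H^{-1}$ and a large $\kappa$ with $\|q_*\|_{H^{-1}_\kappa}\le1/2$. Estimates hold on a small complex neighbourhood of $q_*$. Constants may depend on $q_*$ and $\kappa$, but not on mode numbers.

Gradients refer to the pairing $\langle fg\rangle$. We use the Poisson brackets of Gardner and Magri:
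$$\{F,G\}=\langle\nabla F\,\partial\nabla G\rangle,\qquad\{F,G\}_2=\langle\nabla F\,\mathcal J\nabla G\rangle,\qquad\mathcal J=-\partial^3+4p\partial+2p'.$$
Let $\Delta(\lambda)$ be the discriminant of $-\partial^2+p$. Its gradient is a combination of products of solutions of $-\psi''+p\psi=\lambda\psi$. Hence
$$\mathcal J\nabla\Delta=4\lambda\,\partial\nabla\Delta. \tag{4.1}$$

### Known facts about KdV

The following are from [KP, KMT, KM], rescaled to our normalization. See also [KMMT, §2].

**(K1)** There is a real-analytic diffeomorphism $p\mapsto(z_n)_{n\ne0}$ from mean-zero $H^{-1}$ onto $\{z\in\ell^2:z_{-n}=\bar z_n\}$. It restricts to a diffeomorphism from mean-zero $H^s$ onto the corresponding weighted space, for each $s\ge-1$. The actions $I_n=nz_nz_{-n}$ and angles $\theta_n=\arg z_n$, $n\ge1$, satisfy $\{\theta_n,I_m\}=\delta_{nm}$, and their other brackets vanish.

We set $z(p)=z(p-\langle p\rangle)$ in general. Then $\Delta$ depends only on $\lambda-\langle p\rangle$ and the actions. The reflection $x\mapsto-x$ fixes the actions and reverses the angles [KMo].

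**(K2)** Say that a vector field $X$ has frequencies $\varpi_n$ if $dz_n[X]=i\varpi_nz_n$. The field $p'$ has frequencies $n$. The KdV field has frequencies $n^3+6n\langle p\rangle$ plus a holomorphic function of the actions of size $O(n)$ [KM].

**(K3)** Let $\lambda_0,\lambda_m^\pm$ be the zeros of $\Delta^2-4$, and let $\gamma_m=\lambda_m^+-\lambda_m^-$. Then $4\lambda_m^\pm=m^2+O(m)$ and $|\gamma_m|^2\lesssim m|I_m|$. Distinct gaps $[\lambda_m^-,\lambda_m^+]$ and $[\lambda_n^-,\lambda_n^+]$ are at distance $\sim|n^2-m^2|$. If $\Gamma_m$ encircles the $m$th gap, then
$$\nabla I_m=c_1\oint_{\Gamma_m}\frac{\nabla\Delta}{\sqrt{\Delta^2-4}}\,d\lambda,\qquad\Psi_n:=c_1\frac{\{\theta_n,\Delta\}}{\sqrt{\Delta^2-4}}=\frac{c_2n}{w_n\sqrt{\lambda-\lambda_0}}\prod_{l\ne n}\frac{\varsigma_l^n-\lambda}{w_l}.$$
Here $c_1,c_2$ are absolute constants, $w_l^2=(\lambda_l^+-\lambda)(\lambda_l^--\lambda)$ with $w_l\sim-\lambda$ at infinity, and $|\varsigma_l^n-\lambda_l^+|\lesssim|\gamma_l|$. The last expression for $\Psi_n$ is holomorphic in $p$.

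### The second bracket in these coordinates

**Lemma 4.1.** *For smooth real $p$ with the relevant gaps open, $\{I_n,I_m\}_2=\{\theta_n,\theta_m\}_2=0$. The functions $\mathsf L_{nm}=\{\theta_n,I_m\}_2$ extend holomorphically, and*
$$|\mathsf L_{nn}-n^2|\lesssim n,\qquad|\mathsf L_{nm}|\lesssim\frac{n|I_m|}{|n^2-m^2|}\quad(m\ne n). \tag{4.2}$$

*Proof.* By (4.1) and (K3), $\{I_n,I_m\}_2=0$ and $\mathsf L_{nm}=\oint_{\Gamma_m}4\lambda\Psi_n\,d\lambda$. Also $\oint_{\Gamma_m}\Psi_n\,d\lambda=\delta_{nm}$. Subtract $4\lambda_m^+\delta_{nm}$ and collapse the contour onto the gap. There the product over $l\ne n,m$ is bounded, because $\sum_{l\ne m}|\gamma_l|/|l^2-m^2|\lesssim1$. What remains is $O(|\gamma_n|)$ if $m=n$, and $O\big(n|\gamma_m|^2/(m|n^2-m^2|)\big)$ otherwise. This proves (4.2).

Choose $\Gamma_l$ to avoid $0$. By (4.1), $\partial\nabla I_l=\mathcal J\nabla\tilde I_l$, where
$$\tilde I_l=c_1\oint_{\Gamma_l}\operatorname{arccosh}(\Delta/2)\,\frac{d\lambda}{4\lambda}.$$
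Thus $\{\theta_n,\tilde I_l\}_2$ is constant. By the Jacobi identity, $\{\theta_n,\theta_m\}_2$ is invariant under rotation of each $z_l$. It therefore depends only on the actions and the mean. Reflection fixes these and changes the sign of $\{\theta_n,\theta_m\}_2$, so this bracket vanishes. ∎

Let $\mathcal M(U)=U'+U^2-\kappa^2$. By Lemma 2.1 with $\nu=0$, the relation $p=\mathcal M(U)$ is a holomorphic change of variables between neighbourhoods in $L^2$ and $H^{-1}$. Put $Z_n=z_n\circ\mathcal M$. Then $dZ_n[Y]=dz_n[(\partial+2U)Y]$ and $\|dZ[Y]\|_{\ell^2}\lesssim\|Y\|_2$.

In §§4–5, $U$ is smooth and $S=1+\|U\|_4$. Define
$$\|f\|_{(n)}=\Big\|\frac{n\hat f(m)}{|m^2-n^2|+n}\Big\|_{\ell^2_m}.$$

**Lemma 4.2.** *For smooth mean-zero $\varphi$,*
$$dZ_n[(2U\varphi-\varphi')']=n^2dz_n[\varphi']+\sum_{l\ne0}a_{nl}\,dz_l[\varphi']. \tag{4.3}$$
*The $\ell^1$ norm of $(a_{nl})_l$ over $n/2\le|l|\le2n$ is $O(n)$. Its $\ell^2$ norm over the remaining $l$ is $O(1)$. Moreover, for smooth $f$ and $Y$,*
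$$|dZ_{\pm n}[f]|\lesssim\|f\|_{(n)}, \tag{4.4}$$
$$|dZ_n[(D^2-n^2)Y]|\lesssim\|Y\|_2+nS\|Y\|_{4/3}. \tag{4.5}$$

*Proof.* First let $p$ be real with all gaps open. By (K1),
$$\varphi=\sum_m\big(d\theta_m[\varphi']\nabla I_m-dI_m[\varphi']\nabla\theta_m\big),$$
with convergence in $C^\infty$. Lemma 4.1 gives
$$d\theta_n[\mathcal J\varphi]=\sum_m\mathsf L_{nm}\,d\theta_m[\varphi'],\qquad dI_n[\mathcal J\varphi]=\sum_m\mathsf L_{mn}\,dI_m[\varphi'].$$
Now use $dz_n=z_n(dI_n/2I_n+i\,d\theta_n)$ and the factorization
$$\mathcal J+4\kappa^2\partial=-(\partial+2U)\partial(\partial-2U). \tag{4.6}$$
This yields (4.3), with $a_{nn}=\mathsf L_{nn}-n^2+4\kappa^2$, $a_{n,-n}=0$, and
$$a_{n,\pm m}=\frac m2z_nz_{\mp m}\Big(\frac{\mathsf L_{mn}}{I_n}\pm\frac{\mathsf L_{nm}}{I_m}\Big)=O\Big(\frac{m|z_{\mp m}|}{|n-m|}\Big)\qquad(m\ne n).$$
By (4.2) the quotients have removable singularities. So (4.3) extends to all smooth complex $U$, with the stated bounds. The same argument applies to $Z_{-n}$.

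Take $\varphi=\partial^{-1}(\partial+2U)Y$. Then (4.3) becomes
$$dZ_n[(D^2-n^2+\mathcal R)Y]=\sum_la_{nl}\,dZ_l[Y],\qquad\mathcal RY=\big(4U\partial^{-1}(UY)-2\langle Y\rangle U\big)'. \tag{4.7}$$
Here $\|\partial^{-1}\mathcal RY\|_2\lesssim\|UY\|_1+\|Y\|_1\lesssim\|Y\|_2$.

Since $|m|/|m^2-n^2-iAn|\lesssim A^{-1/2}$, a Neumann series solves $(D^2-n^2-iAn+\mathcal R)Y=f$ for a large constant $A$. The solution is smooth and satisfies $n\|Y\|_2\lesssim\|f\|_{(n)}$. By (4.7), $|dZ_n[f]|\lesssim n\|Y\|_2$. This proves (4.4).

Finally, (4.4) gives $|dZ_l[Y]|\lesssim\|Y\|_*$ and $|dZ_n[\mathcal RY]|\lesssim nS\|Y\|_{4/3}$. Inserting these in (4.7) proves (4.5). ∎

## 5. An integrable flow with the Benjamin dispersion

For $\eta\ge\eta_0\gg1$, let $\lambda(\eta,p)$ be the point below the spectrum at which $\Delta=2\cosh\pi\eta$. The Floquet solution is $\exp(\eta x/2+\partial^{-1}y)$, where
$$y'+\eta y=p-y^2-\langle p-y^2\rangle,\qquad\lambda=-\eta^2/4+\langle p-y^2\rangle.$$
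Solving for $y$ by contraction in $L^2$ extends $\lambda$ holomorphically. It also shows that $\alpha:=\eta^2+4\lambda+4\kappa^2$ is bounded uniformly in $\eta$.

Let $g=\nabla\lambda(\eta,\cdot)$. Then $\langle g\rangle=1$ and $\mathcal Jg=4\lambda g'$. Define
$$h=\frac{2Ug-g'}{2(\eta^2-\alpha)},\qquad\rho=g+2h'-1.$$
By (4.6), $g'=-2(\partial+2U)h'$. It follows that $\langle\rho\rangle=0$ and
$$(\eta^2-\alpha+D^2)h=U(1+\rho),\qquad\rho'=-4Uh', \tag{5.1}$$
$$\rho+\rho^2/2=2h'^2-2(\eta^2-\alpha)h^2+\text{const}. \tag{5.2}$$

Our model vector field is
$$X(U)=-U'''+6(U^2-\kappa^2)U'+\nu X_1(U),\qquad X_1(U)=\frac2\pi\int_0^\infty\big(U'-1_{\eta>\eta_0}\eta^2h'\big)\,d\eta.$$
In the variable $p$, it is a superposition of the KdV field, the field $p'$, and the fields $g'$. All of these preserve the actions.

Call a symbol $\beta$ *admissible* if it is odd, $|\beta(\xi)|+|\xi\beta'(\xi)|\lesssim1$, and it is holomorphic in $U$ and real for real $U$.

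**Lemma 5.1.** *We have*
$$X(U)=i\omega(D)U+(2U^3-6\kappa^2U)'+i\beta(D)U+T_0(U,U,U)+f_0. \tag{5.3}$$
*Here $\beta$ is admissible and $|\hat f_0(m)|\lesssim S^4/(1+|m|)$. With $\xi=\xi_1+\xi_2+\xi_3$, the symbol of $T_0$ is*
$$\frac{2i\nu\xi}{\xi_1+\xi_2}\Big(\frac{\xi_1}{|\xi|+|\xi_1|}+\frac{\xi_2}{|\xi|+|\xi_2|}\Big). \tag{5.4}$$
*The operator $T_0$ is bounded from $L^4\times L^4\times L^4$ to $L^{4/3}$.*

*Proof.* By (5.1), $\|\rho\|_\infty\lesssim\|h'\|_2\lesssim\eta^{-1}(1+\|\rho\|_\infty)$. So $\|\rho\|_\infty\lesssim\eta^{-1}$. Hence $|h'|+\eta|h|$ is $O(\eta^{-1})$ in $L^2$, $O(S\eta^{-1})$ in $L^4$, and $O(\eta^{-1/2})$ in $L^\infty$. By (5.2),
$$\|\rho\|_2\lesssim\min(\eta^{-3/2},S^2\eta^{-2}),\qquad\|\rho\|_4\lesssim S\eta^{-3/2}.$$
With $h_0=(\eta^2+D^2)^{-1}U$, we get $\|(h-h_0)'\|_2+\eta\|h-h_0\|_2\lesssim S^2\eta^{-5/2}$. Put $U_\pm=(1\pm\partial/\eta)^{-1}U$. Then (5.2) gives
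$$\rho=-2\eta^{-2}\big(U_+U_--\langle U_+U_-\rangle\big)+O_{L^{4/3}}(S^3\eta^{-7/2}).$$

Insert this in the identity
$$U'-\eta^2h'=\frac{D^2-\alpha}{\eta^2-\alpha+D^2}U'-\frac{\eta^2\partial}{\eta^2-\alpha+D^2}(U\rho). \tag{5.5}$$
Note that $\frac2\pi\int_0^\infty\xi^3(\xi^2+\eta^2)^{-1}d\eta=\xi|\xi|$. In the first term, the effects of $\alpha$ and of the cutoff at $\eta_0$ integrate to admissible multipliers. So does the contribution of $\langle U_+U_-\rangle$. Up to an error of the form $f_0$, what remains of $\nu X_1$ is
$$T_0=\frac{4\nu}\pi\int_0^\infty\frac\partial{\eta^2+D^2}(UU_+U_-)\,d\eta.$$
Symmetrizing in $\xi_1,\xi_2$ and using partial fractions gives (5.4).

For the last assertion, project $T_0$ to a dyadic frequency $M$ and put $\eta=tM$. The outer multiplier, together with $d\eta$, is dominated by $\min(t,1/t)\,dt/t$ times the maximal operator. Either one of $U_\pm$ has frequency above $M/100$, or $U$ has frequency $\sim M$. The square function in $M$ of that factor has $L^4$ norm $O(\log(2+t)\|U\|_4)$. The other two factors are dominated by maximal functions. The Littlewood–Paley and Fefferman–Stein inequalities finish the proof, which applies equally to three different inputs. ∎

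**Lemma 5.2.** *The frequencies of $X$ are $\omega(n)+6n\langle p\rangle+\omega_n^*$, where $\omega_n^*$ is holomorphic, depends only on the actions, and is $O(n)$. For real $p,\tilde p$ near $q_*$,*
$$\sup_n|\omega_n^*(p)-\omega_n^*(\tilde p)|\lesssim\|I(p)-I(\tilde p)\|_{\ell^2}. \tag{5.6}$$

*Proof.* By (5.5) and $\|U\rho\|_1\lesssim\eta^{-3/2}$,
$$X_1=i(D|D|+\beta(D))U+F',$$
with $\beta$ bounded and $\|F\|_*\lesssim1$. Hence $\|X_1-nU'\|_{(n)}\lesssim n$. By (4.4), the frequency $\varpi_n$ of $X_1$ satisfies $|(\varpi_n-n^2)z_n|\lesssim n$. The maximum principle in the variable $z_n$ gives $|\varpi_n-n^2|\lesssim n$ on a smaller neighbourhood. With (K2), this shows $\omega_n^*=O(n)$.

This argument is uniform if the $\eta$-integrals representing $X_1$ and $\xi|\xi|$ are truncated. By Vitali's theorem, holomorphy and the linear identities below therefore pass from the individual fields to their superposition.

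Let $A_{nm}=\partial\omega_n^*/\partial I_m$. This matrix is symmetric, because each field is Hamiltonian. Since $\omega_n^*$ is a radial function of $z_m$, Cauchy's estimates for its first two derivatives give $|A_{nm}|\lesssim n/m$. By symmetry,
$$|A_{nm}|\lesssim\min(n/m,m/n).$$

Each field is also Hamiltonian for the second bracket. The Hamiltonians of the KdV field, $p'$ and $g'$ are $\frac12\langle p^2\rangle$, $\frac12\langle p\rangle$ and $\frac14\log|\lambda|$, respectively. Differentiate $\{\theta_n,\theta_m\}_2=0$ along these fields and use the Jacobi identity. The terms from $6n\langle p\rangle$ cancel, since $\{\theta_n,\langle p\rangle\}_2=2n$. We obtain
$$\sum_l\mathsf L_{nl}A_{ml}=\sum_l\mathsf L_{ml}A_{nl}.$$
By (4.2) and $\sum|I_l|/l\lesssim1$, it follows that
$$|(\mathsf L_{nn}-\mathsf L_{mm})A_{nm}|\lesssim\sum_{l\ne m}\frac{m|I_l|}{|m^2-l^2|}\frac nl+\sum_{l\ne n}\frac{n|I_l|}{|n^2-l^2|}\lesssim n.$$
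Hence $|A_{nm}|\lesssim(1+|n-m|)^{-1}$. By density, this holds at all real points near $q_*$. Now change the actions one at a time, keeping the angles of $q_*$, and apply Cauchy–Schwarz. This gives (5.6). ∎

## 6. Approximate Birkhoff coordinates for the Benjamin equation

From now on $S=S(q)=1+\|\partial^{-1}q\|_4$.

**Proposition 6.1.** *There is a ball $\mathcal B$ about $q_*$ in complex mean-zero $H^{-1}$ with the following property. For each $n\ge1$ there are functions $\zeta_n,\beta_n,e_n$ such that smooth real solutions of (1.1) in $\mathcal B$ satisfy*
$$\dot\zeta_n=i\big(\omega(n)+\omega_n^*(q)+\beta_n\big)\zeta_n+e_n. \tag{6.1}$$
*The function $\zeta_n$ is holomorphic on $\mathcal B$. The functions $\beta_n,e_n$ are holomorphic along complex lines in $\mathcal B\cap C^\infty$, and $\beta_n$ is real for real $q$. They satisfy*
$$|\zeta_n-z_n|\lesssim1/n,\qquad|\beta_n|+n|e_n|\lesssim S^4. \tag{6.2}$$
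*For real $q,\tilde q\in\frac12\mathcal B$,*
$$\|q-\tilde q\|_{H^{-1}}\lesssim\|\zeta(q)-\zeta(\tilde q)\|_{\ell^2}. \tag{6.3}$$

*Proof.* Let $n\ge n_0\gg\kappa$. Define $V$ by (2.5) with $K=n/100$ and $w=V$. The Fourier coefficients of $v-\mathcal Gq$ are $O(1/(1+|m|))$, so $\|V\|_4\lesssim S$. Abbreviate $B=B_K(V,V)$. By (2.1) and (2.4),
$$n\|r\|_2+\|r'\|_2+n^{-1}\|B\|_2\lesssim S^2,\qquad\|\mathcal Q\|_*\lesssim S^4.$$
For complex $q$, the symbol $\mathcal DV$ denotes the right side of (2.6).

**Step 1: the corrected potential.** Consider the cubic expression
$$T=6rV'+2n^{-2}(VB)'-T_0(V,V,V).$$
It has the form $F_1+n^{-1}F_2'$ with $\|F_i\|_{4/3}\lesssim S^3$. Its symmetric symbol $\tau$ is tame, odd and purely imaginary.

Where $\xi=\xi_1+\xi_2+\xi_3$ has size $n$, the symbol $\tau$ is bounded and has Lipschitz constant $O(1/n)$. To check this for (5.4), note that it is $\pm2i\nu$ times a divided difference of $x/(1+|x|)$, taken at $\xi_1/|\xi|$ and $-\xi_2/|\xi|$.

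Put
$$\phi(\xi)=\chi\big(4(|\xi|-n)/n\big),\qquad\vartheta(\xi)=\tau(\xi,\xi,-\xi),\qquad\tilde\tau=\phi(\xi)(\tau-\vartheta(\xi)).$$
Let $j_k=\xi_k-\xi$, and let $j_{\min}\le j_{\rm med}$ be the two smallest $|j_k|$. Then $|\tilde\tau|\lesssim\min(1,j_{\rm med}/n)$. Define
$$\sigma=\frac{\tilde\tau}{i(\omega(\xi)-\sum\omega(\xi_k))}\quad\text{if }j_1j_2j_3\ne0,\qquad\sigma=0\quad\text{otherwise}.$$
Let $N=\max|\xi_k|\gtrsim n$. If $N\gg n$ then $j_{\rm med}\sim N$, because $\sum j_k=-2\xi$. So in all cases (2.3) gives
$$|\sigma|\lesssim N^{-2}j_{\min}^{-1}. \tag{6.4}$$

The number $\epsilon_n=\vartheta(n)/(4in)$ is real and $O(1/n)$. Set
$$W_2=n^{-2}\partial(R_\kappa-R_K)(V,V),\qquad W_3=\sigma(V,V,V),$$
$$U=(1+\epsilon_n)V+W_2+W_3,\qquad\zeta_n=Z_n(U).$$

Split $\sigma$ according to which $|j_k|$ is smallest. Then $\hat W_3(\xi)$ is a sum of three expressions of the form
$$\sum_{j\ne0}\hat V(\xi-j)\sum_\eta c(\xi,j,\eta)\hat V(\eta)\hat V(j-\eta), \tag{6.5}$$
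with $c$ tame and $|c|\lesssim n^{-2}/|j|$. Thus $\|W_2\|_*+\|W_3\|_*\lesssim n^{-2}$. Both functions have frequencies $O(n)$. Since also $\|r\|_*\lesssim1/n$, we obtain
$$\|U-V\|_2+\|\mathcal M(U)-q\|_{H^{-1}}\lesssim1/n,\qquad\|U-V\|_4\lesssim S/n. \tag{6.6}$$

We also need
$$\|W_2\|_2+\|W_3\|_2\lesssim S^2/n^2. \tag{6.7}$$
For $W_2$ this is (2.4). For $W_3$, summation by parts bounds the inner sum in (6.5) by $n^{-2}|j|^{-1}V^\sharp(j)$, where
$$V^\sharp(j)=\sup_k\Big|\sum_{\eta\le k}\hat V(\eta)\hat V(j-\eta)\Big|.$$
By the Hausdorff–Young inequality, convolution with $\hat V$ maps $\ell^2$ to $\ell^4$ with norm $O(S)$. The Christ–Kiselev maximal theorem [CK] gives the same bound for its maximal truncation. So $\|V^\sharp\|_{\ell^4}\lesssim S$, and (6.7) follows.

**Step 2: negligible terms.** Write $f\equiv0$ if
$$dZ_n(U)[f]=i\beta Z_n+O(S^4/n),\qquad\beta=O(S^4),$$
with $\beta$ real for real $q$ and both terms holomorphic in $q$. We have $f\equiv0$ in each of the following cases.

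- **(a)** $|\hat f(m)|\lesssim S^4\big((1+|m|)^{-1}+|m|/n^2\big)$. This follows from (4.4). It includes the case $\|f\|_*\lesssim S^4/n$.
- **(b)** $f=i\beta(D)U$ with $\beta$ admissible. Subtract the translation $\beta(n)U'/n$, which only rotates $Z_n$. The remaining symbol is $O(||m|-n|/n)$, so (4.4) applies.
- **(c)** $f=y(D)F$, with $\|F\|_{4/3}\lesssim S^3$, $y$ tame and $|y(m)|\lesssim||m|-n|/n$. Then $f=(D^2-n^2)Y$, with $\|Y\|_{4/3}\lesssim S^3n^{-2}$ and $\|Y\|_2\lesssim S^3n^{-3/2}$. Apply (4.5).

We will show that $U_t-X(U)\equiv0$.

**Step 3: the term $E$.** Let $Y=(\partial+2U)^{-1}B'$, so that $\|Y\|_2\lesssim nS^2$. We have
$$\mathcal A(E-Y)=\mathcal Q+2(U-V)Y-2R(V,Y).$$
The right side is $O(S^4)$ in the norm $\|\cdot\|_*$. By Lemma 2.1, $E-Y$ satisfies (a), and $\|E-Y\|_2\lesssim S^4$.

For $|m|\ge n/4$ we have $\hat B(m)=0$, so $|\hat Y(m)|\lesssim\|UY\|_1/|m|\lesssim S^2$. By (4.4),
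$$|dZ_l[Y]|\lesssim S^2\qquad\text{for }n/2\le|l|\le2n.$$
In particular $\epsilon_nY\equiv0$.

Apply (4.3) with $\varphi=B-\langle B\rangle$. Since $dz_l[\varphi']=dZ_l[Y]$, the sum over $l$ is $O(nS^2)$. Hence $Y\equiv n^{-2}(2U\varphi-\varphi')'$. The term $n^{-2}\langle B\rangle U'$ is a negligible translation, and $n^{-2}((U-V)B)'$ satisfies (a). Therefore
$$(1+\epsilon_n)E\equiv2n^{-2}(VB)'-n^{-2}B''.$$

**Step 4: comparison with the model.** By (6.7) and (a),
$$(1+\epsilon_n)(2V^3-6\kappa^2V)'-(2U^3-6\kappa^2U)'\equiv-4\epsilon_n(V^3)'.$$
The terms $\epsilon_nrV'$ and $f_0$ satisfy (a). So does $T_0(U,U,U)-T_0(V,V,V)$, by (6.6). Subtracting (5.3) from the equation for $U$ gives
$$U_t-X(U)\equiv\big(T-4\epsilon_n(V^3)'+\mathcal DW_3\big)+\big(\mathcal DW_2-n^{-2}B''\big). \tag{6.8}$$

Decompose
$$T-4\epsilon_n(V^3)'=\tilde\tau(V,V,V)+(1-\phi(D))T+\big((\phi\vartheta)(D)-4i\epsilon_nD\big)V^3.$$
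The last two terms are covered by (c). For the last one, the choice of $\epsilon_n$ makes the symbol vanish at $\pm n$.

The symbol $\tilde\tau$ vanishes when two of the $j_k$ do. So the part of $\tilde\tau(V,V,V)$ with $j_1j_2j_3=0$ equals $i\beta(D)V$, where
$$i\beta(\xi)=3\sum_\eta\tilde\tau(\xi,\eta,-\eta)\hat V(\eta)\hat V(-\eta).$$
This is negligible by (b), (a) and (6.6). The other part of $\tilde\tau(V,V,V)$ is cancelled by $\mathcal DW_3$. Using (2.2) to compute $\mathcal DW_2$, we reduce (6.8) to
$$3\sigma(V,V,\mathcal DV)+2n^{-2}\partial(R_\kappa-R_K)(V,\mathcal DV)-n^{-2}B_\kappa(V,V)''. \tag{6.9}$$

We claim that each term is $O(S^4/n)$ in the norm $\|\cdot\|_*$. This is clear for the third. By (2.6) and Step 3,
$$\mathcal DV=(n+\partial)(f_1+f_2),\qquad\|f_1\|_{4/3}\lesssim S^3,\qquad\|f_2\|_2\lesssim S^4.$$
Absorb $n+\partial$ into the symbols. The second term in (6.9) then has a tame symbol of size $O(1/n)$, so (2.1) applies.

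By (6.4), the first term takes the form (6.5), with $|c|\lesssim1/(n|j|)$ and one factor replaced by $\hat f_1+\hat f_2$. If this is an inner factor, apply (2.1) to the inner sum. If it is the outer factor, use $\|\hat f_1+\hat f_2\|_{\ell^4}\lesssim S^4$. In both cases Hölder's inequality controls the sum over $j$. This proves the claim, and so $U_t-X(U)\equiv0$.

**Step 5: conclusion.** Let $p=\mathcal M(U)$. By (6.6), Lemma 5.2 and Cauchy's estimates,
$$\zeta_n-z_n(q)=O(1/n),\qquad6n\langle p\rangle+\omega_n^*(p)-\omega_n^*(q)=O(1).$$
Absorb the second quantity into $\beta_n$. This proves (6.1) and (6.2) for $n\ge n_0$.

For $n<n_0$, take $K=n_0/100$ and $U=V$. The Fourier coefficients of $U_t-X(U)$ are $O_{n_0}((1+|m|)S^4)$, so (4.4) suffices.

In all cases $|\zeta_n-z_n|\le C/\max(n,n_0)$ on $\mathcal B$, with $C$ independent of $n_0$. Hence $\zeta-z$, as a map into $\ell^2$, has Lipschitz constant $O(n_0^{-1/2})$ on $\frac12\mathcal B$. Fixing $n_0$ large and using (K1) gives (6.3). ∎

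## 7. Proof of Theorem A

The symmetry $q\mapsto q(t,x+6ct)+c$ reduces part 1 to mean-zero solutions.

### Space-time bounds

Use (2.5) with $K=\kappa$ fixed and $w=v$. The map $q\mapsto v-\mathcal Gq$ is bounded and holomorphic into $L^4$. So $S\sim1+\|v\|_4$, and
$$|\widehat{\mathcal Dv}(m)|\lesssim(1+|m|)S^4. \tag{7.1}$$
Let a smooth solution satisfy $\|q\|_{H^{-1}_\kappa}\le1$ on a short interval $I$. Lemma 2.2 with $b=N=|I|^{-1/3}$, together with Bernstein's inequality, gives
$$\int_IS^4\lesssim|I|^{2/3}+|I|^{1/6}\int_IS^4.$$
Hence
$$\int_IS^4\lesssim|I|^{2/3}. \tag{7.2}$$

Now let $q,\tilde q$ be smooth solutions that stay in $\frac12\mathcal B$ on $[0,t_0]$, with $t_0$ small. Put $d=\sup_t\|q-\tilde q\|_{H^{-1}}$, $\bar S=S(q)+S(\tilde q)$, and
$$G=\bar S^4d+\bar S^3\|\partial^{-1}(q-\tilde q)\|_4.$$
Any function that is holomorphic along complex lines and bounded by $S^4$ changes by $O(G)$ between $q$ and $\tilde q$. This is Cauchy's estimate on the line through the two points. It applies to $\beta_n$, to $ne_n$, and to $\widehat{\mathcal Dv}(m)/(1+|m|)$.

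Let $x=\|v-\tilde v\|_{L^4_{t,x}}$. Lemma 2.2 and (7.2) give $x^4\lesssim d^4+d^3x$, so $x\lesssim d$. Consequently $\int_0^{t_0}G\lesssim t_0^{1/2}d$, and
$$\int_0^{t_0}n|e_n|\lesssim1,\qquad\int_0^{t_0}\big(|\beta_n-\tilde\beta_n|+n|e_n-\tilde e_n|\big)\lesssim t_0^{1/2}d. \tag{7.3}$$

### Uniqueness of limits

Let $q$ and $\tilde q$ be limits in $C_tH^{-1}$ of smooth solutions, with $q(0)=\tilde q(0)=q_*$. Choose $t_0$ so small that both stay in $\frac14\mathcal B$. By (7.3), the functions $\beta_n$ and $e_n$ converge in $L^1_t$ along the approximating sequences. So (6.1) and (7.3) hold for the limits.

The frequency in (6.1) is real. Therefore
$$|\zeta_n|+|\tilde\zeta_n|\lesssim c_n:=|z_n(q_*)|+1/n,\qquad(c_n)\in\ell^2.$$
Let $\delta_n=\sup_{[0,t_0]}|\zeta_n-\tilde\zeta_n|$. Then $\delta\in\ell^2$, and $d\lesssim\|\delta\|_{\ell^2}$ by (6.3).

Since $\partial_t|\zeta_n|^2=2\operatorname{Re}(\bar\zeta_ne_n)$, the bounds (7.3) give
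$$n\big||\zeta_n|^2-|\tilde\zeta_n|^2\big|\lesssim\delta_n+c_nd.$$
The function $z_n-\zeta_n$ has size and Lipschitz constant $O(1/n)$. So the same bound holds for $|I_n(q)-I_n(\tilde q)|$. By (5.6),
$$|\omega_n^*(q)-\omega_n^*(\tilde q)|\lesssim\|\delta\|_{\ell^2}\qquad\text{uniformly in }n.$$

Subtract the two copies of (6.1) and use (7.3) again. We obtain
$$\delta_n\lesssim t_0^{1/2}c_n\|\delta\|_{\ell^2}.$$
For small $t_0$ this forces $\delta=0$, so $q=\tilde q$ on $[0,t_0]$. By time translation and reversal, the set of times at which two such limits agree is open. It is also closed. Hence they agree on their whole common interval.

### Existence and continuity

Let smooth data $q_k(0)$ converge in $H^s$, where $-1\le s<0$, and fix $T$. By Theorem B,
$$\sup_k\sup_{|t|\le T}\|q_k(t)\|_{H^{-1}_\kappa}\to0\qquad(\kappa\to\infty).$$
For $s>-1$, combine Theorem B with
$$\int_{\kappa_1}^\infty\kappa^{2s+1}\|q\|_{H^{-1}_\kappa}^2\,d\kappa\sim\sum_m(\kappa_1^2+m^2)^s|\hat q(m)|^2.$$
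In both cases the functions $q_k(t)$ are bounded in $H^s$ with uniformly small tails. They therefore lie in a compact subset of $H^s$.

For a fixed large $\kappa$, the functions $v_k(t)$ then lie in a compact subset of $L^2$. Their Fourier coefficients are equicontinuous in time, by (7.1) and (7.2). By Arzelà–Ascoli, $(v_k)$ is precompact in $C_tL^2$. Hence $(q_k)$ is precompact in $C_tH^{-1}$, and so in $C_tH^s$.

By uniqueness of limits, the whole sequence converges, and the limit depends only on the limiting datum. A diagonal argument shows that the resulting map is continuous. This proves part 1.

### Ill-posedness

We adapt Molinet's argument [Mo]. Fix a large $\kappa$ and a small $\delta>0$, and let
$$q_k(0)=\delta\big((1+\cos x)\cos kx\big)'.$$
These data tend to $0$ in $H^s$ for $s<-1$. By Theorem B, $\|v_k(t)\|_2\lesssim\delta$ on $[0,1]$. By (2.5),
$$(2\kappa+i)\hat v_k(t,1)=\hat q_k(t,1)-\sum_m\big(1+R(m,1-m)\big)\hat v_k(t,m)\hat v_k(t,1-m). \tag{7.4}$$

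In $L^2$ we have $v_k(0)=\delta(1+\cos x)\cos kx+O(\delta^2)+o(1)$. So at $t=0$ the right side of (7.4) is $-\delta^2/2+O(\delta^3)+o(1)$. By equicontinuity, its average over $[0,t_1]$ has modulus at least $\delta^2/4$, for all small $t_1$ and large $k$.

Suppose that $q_k(t)\to0$ in distributions for a.e. $t\in(0,t_1)$. Then (2.5) gives $\limsup_k|\hat v_k(t,m)|\lesssim\delta^2/(1+|m|)$ for those $t$. So the terms of (7.4) with $|m|\le M$ have average $O(\delta^4)+o(1)$ as $k\to\infty$.

For $|m|>M$, the phase $\omega(m)+\omega(1-m)$ has size $m^2$. Integrating by parts in time, and using (7.1) and (7.2), bounds the average of these terms by $O(t_1^{-1}M^{-1/2})$.

Letting $k\to\infty$ and then $M\to\infty$ gives $\delta^2\lesssim\delta^4$. This is false for small $\delta$, which proves part 2. ∎
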